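\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathbf{N}}
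\newcommand{\bj}{\mathbf{j}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\title{Sharp Fujita-type bounds for jet ampleness in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
As a substitute for Fujita's conjecture, which fails in positive characteristic, Murayama conjectured polynomial bounds for the \(\ell\)-jet ampleness of \(\lvert K_X+aK_X+bL\rvert\) and of its Frobenius-stable subsystem. We prove this conjecture in every dimension \(n\) and every characteristic, with the least possible value \(a=1\) and with \(b\) quadratic in \(n\). For each \(a\ge1\), we show that the optimal \(b\) is asymptotic to \(\ell^n/(n^n(a+1)^{n-1})\). For \(a=0\), we find the exact rate at which Fujita's freeness conjecture fails for Frobenius-stable sections. The proofs rest on an index bound for Cartier operators on filtered algebras.
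\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In this paper, \(X\) is a smooth projective variety of dimension \(n\ge2\) over an algebraically closed field \(k\), and \(L\) is an ample divisor on \(X\).

\subsection{Background}
Fujita predicted that \(K_X+(n+1)L\) is free and that \(K_X+(n+2)L\) is very ample. Over the complex numbers, Han \cite{Han26} proved a linear bound for freeness, and a proof of the bound \(n+1\) appears in the preprint \cite{OAI26}. For higher jets, Demailly \cite{Dem96} showed that \(2K_X+bL\) generates \(\ell\)-jets at each point once \(b\ge2+\binom{3n+2\ell-1}{n}\). This bound is exponential in \(n\), and is asymptotic to \(2^n\ell^n/n!\) for large \(\ell\).

In characteristic \(p>0\), no uniform \(b\) makes \(K_X+bL\) free, already for surfaces \cite{GZZ22}. A second copy of \(K_X\) restores freeness and very ampleness on surfaces \cite{DCF15}.

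\subsection{Murayama's conjecture}
For a divisor \(P\) in characteristic \(p\), Schwede \cite{Sch14} defines \(S^0(K_X+P)\) as the image of the trace of Frobenius
\[
\Tr_q\colon H^0(X,K_X+qP)\longrightarrow H^0(X,K_X+P)
\]
for all large powers \(q\) of \(p\). In characteristic zero we put \(S^0=H^0\). A space of sections of a divisor \(D\) is \textsl{\(\ell\)-jet ample} if it surjects onto \(\cO_X(D)\otimes\cO_X/\prod_i\fm_{x_i}^{\ell_i}\) whenever the closed points \(x_i\) are distinct and \(\sum_i\ell_i=\ell+1\).

\begin{conjecture}[{\cite[Conjecture 1.2.2]{Mur24}}]\label{conj}
For each \(\ell\ge0\), there are integer-valued polynomials \(a_\ell(n)\) and \(b_\ell(n)\) such that \(S^0(K_X+a_\ell(n)K_X+b_\ell(n)L)\), and hence the complete linear system, is always \(\ell\)-jet ample.
\end{conjecture}

Murayama treats surfaces, with \(a_\ell=4+2\ell\), and complex varieties, with \(a_\ell=n+\ell\) \cite[Theorems D and E]{Mur24}. He reduces the general case to a uniform lower bound for Seshadri constants of adjoint divisors. For threefolds, R\"osler \cite{Ros26} obtained such a bound away from finitely many curves.

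\subsection{Main results}
\subsubsection*{Polynomial bounds}
We prove Conjecture \ref{conj} with a coefficient of \(K_X\) that depends on neither \(n\) nor \(\ell\).

\begin{mainthm}\label{thm:A}
Let \(a\ge1\), \(\ell\ge0\), and \(b\) be integers. Then \(S^0(K_X+aK_X+bL)\) is \(\ell\)-jet ample if
\[
b\ge8an(\ell+1)\Bigl(1+\frac{\ell+1+\log n}{an}\Bigr)^n,
\]
and also if \(a\ge(\ell+1)(1+\log n)\) and \(b\ge15an\). In particular, \(S^0(2K_X+bL)\) is \(\ell\)-jet ample for
\[
b\ge22(\ell+1)\,n^2\Bigl(1+\frac{\ell}{n}\Bigr)^n,
\]
so Conjecture \ref{conj} holds with \(a_\ell(n)=1\) and \(b_\ell(n)=22(\ell+1)3^\ell n^2\).
\end{mainthm}

By \cite{GZZ22}, the value \(a_\ell(n)=1\) cannot be lowered.

\subsubsection*{The optimal coefficient of \(L\)}
For jets of high order, we determine the best \(b\) asymptotically for every \(a\ge1\). The answer does not depend on the characteristic, and it is the same for \(S^0\) and for \(H^0\).

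\begin{mainthm}\label{thm:B}
For every \(\delta>0\), there is a constant \(N=N(n,\delta)\) with the following property. Let \(a\ge1\) and \(\ell\ge Na\) be integers, and set
\[
b_*\coloneqq\frac{\ell^n}{n^n(a+1)^{n-1}}.
\]
\begin{enumerate}
\item[\((i)\)] If \(b\ge(1+\delta)b_*\), then \(S^0(K_X+aK_X+bL)\) is \(\ell\)-jet ample.
\item[\((ii)\)] Over every \(k\), there is a pair \((X,L)\) such that \(\lvert K_X+aK_X+bL\rvert\) is not \(\ell\)-jet ample for any \(b\le(1-\delta)b_*\).
\end{enumerate}
\end{mainthm}

When \(a=0\), the coefficient \(b\) has to grow with \(K_X\). Schwede \cite{Sch14} asked whether Fujita's bounds hold for \(S^0\). The next theorem says exactly how badly the freeness bound can fail.

\begin{mainthm}\label{thm:C}
There is a constant \(C_n\) such that the following holds over every \(k\) of positive characteristic. Suppose that \(\kappa L-K_X\) is nef for some \(\kappa\ge1\), and set \(\alpha\coloneqq(\kappa/(n-1))^{1/n}\).
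\begin{enumerate}
\item[\((i)\)] If \(b\ge(\ell+1)(\alpha^{n-1}+C_n\alpha^{n-2})\), then \(S^0(K_X+bL)\) is \(\ell\)-jet ample.
\item[\((ii)\)] There are such triples \((X,L,\kappa)\), with \(\kappa\) arbitrarily large, for which \(S^0(K_X+bL)\) has a base point whenever \(1\le b\le\alpha^{n-1}-C_n\alpha^{n-2}\).
\end{enumerate}
\end{mainthm}

\subsubsection*{Seshadri constants and the method of proof}
Along the way, we prove the lower bound for Seshadri constants conjectured in \cite[\S1.3]{Mur24}, in a form that is optimal up to an additive constant.

\begin{mainthm}\label{thm:D}
There is a constant \(C_n\) such that the following holds for all integers \(m\ge n+2\).
\begin{enumerate}
\item[\((i)\)] At every closed point \(x\in X\), we have \(\varepsilon(K_X+15nL;x)\ge1\) and
\[
\varepsilon(K_X+mL;x)\ge nm^{1/n}-C_n.
\]
\item[\((ii)\)] Over every \(k\), there is a triple \((X,L,x)\) with \(\varepsilon(K_X+mL;x)\le nm^{1/n}+C_n\).
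\end{enumerate}
\end{mainthm}

We bound all the successive minima of \(K_X+mL\), in the sense of Ambro and Ito \cite{AI20}, by descending induction on the dimension of a base locus \(W\). A weighted count of sections bounds an \(F\)-threshold along \(W\) from below. In the other direction, \(F\)-adjunction \cite{Sch09} turns a large threshold into a Cartier operator on \(W\) that lowers degrees quickly, and our index bound (Theorem \ref{thm:index}) forbids this. Neither Kodaira vanishing nor resolution of singularities is needed.

The idea of feeding adjoint sections back into an estimate for the base loci is Demailly's \cite{Dem93}. Cutting down by multiplying sections modulo Frobenius powers appears in work of Cascini, Tanaka, and Xu \cite{CTX15}. The passage from Frobenius powers to jets of adjoint divisors comes from \cite{MS14,Mur24}.

\begin{remark}
We do not obtain the optimal dependence on \(n\) for fixed \(\ell\). In particular, we do not know whether \(15n\) can be replaced by \(n+2\) in positive characteristic. For surfaces and small \(\ell\), the constants in \cite{DCF15,Mur24} are smaller than those of Theorem \ref{thm:A}. Theorem \ref{thm:C}\((ii)\) concerns \(S^0\) only.
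\end{remark}

\subsection*{Outline}
The count of sections is in \S\ref{sec:count}, and the index bound is in \S\ref{sec:cartier}. We combine them in \S\ref{sec:minima} and deduce Theorem \ref{thm:D}\((i)\). The statements on jet ampleness are proved in \S\ref{sec:jets}. One family of examples, built in \S\ref{sec:examples}, gives part \((ii)\) of Theorems \ref{thm:B}, \ref{thm:C}, and \ref{thm:D}.

\subsection*{Notation}
Varieties and curves are integral, \(e\) is Euler's number, and \(K\coloneqq K_X\). In characteristic \(p\), the letter \(q\) denotes a power of \(p\). Nonpositive powers of an ideal are the unit ideal. We use freely that \(K+(n+1)L\) is nef \cite{Mor82}.

In \S\S\ref{sec:count}--\ref{sec:jets}, \emph{the field \(k\) is uncountable of characteristic \(p>0\)}. This loses nothing. Our statements are unaffected by enlarging \(k\), and our constants do not depend on \(p\). In characteristic zero, spread out \(X\), \(L\), and the given points or curve over a finitely generated ring. After shrinking the base, \(H^0\) commutes with base change, and degrees and multiplicities are constant. The conclusions then pass from a closed fiber to the generic fiber.

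\section{Frobenius powers, degree filtrations, and base loci}\label{sec:count}
\subsection{Frobenius powers}
On a smooth \(n\)-fold, let \(\sigma\) be a local function, \(\fa\) an ideal, and \(\fm\) the ideal of a finite set. By \cite[Lemma 1.6]{Fed83} and the pigeonhole principle, respectively,
\begin{gather}
\Tr_q(\sigma\omega)\subseteq\fa\omega\iff\sigma\in\fa^{[q]},\label{eq:fedder}\\
\fm^s\subseteq\bigl(\fm^{\lceil(s+n)/q\rceil-n}\bigr)^{[q]}.\label{eq:pigeon}
\end{gather}
Let \((O,\fp)\) be a regular local \(k\)-algebra of dimension \(c\). A \textsl{socle element} is an element of \((\fp^{[q]}:\fp)\) that is not in \(\fp^{[q]}\).

\begin{lemma}\label{lem:socle}
Let \(S\subseteq\fp\) generate an ideal containing \(\fp^N\), and fix generators of \(\fp\). Any \(\sigma\notin\fp^{[q]}\) becomes a socle element after multiplication by elements of \(S\) and by fewer than \(N\) of the generators.
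\end{lemma}
\begin{proof}
Multiply by elements of \(S\) for as long as the product can be kept outside \(\fp^{[q]}\). Then do the same with the generators.
\end{proof}

Identify \(\widehat O\) with a power series ring in \(c\) variables over a field. For \(0\ne f\in\widehat O\), let \(\nu(f)\in\NN^c\) be the least exponent of \(f\) in the graded lexicographic order, and let \(\lvert\nu(f)\rvert\) be its largest entry. The map \(\nu\) is additive, and \(\lvert\nu(f)\rvert<q\) implies \(f\notin\fp^{[q]}\). The following is the argument of \cite{dFEM04,TW04}.

\begin{lemma}\label{lem:colength}
Let \(c\ge1\) and \(\rho>0\). Let \(\fa\subseteq O\) be an ideal such that \(\lvert\nu(f)\rvert\ge j\rho\) for all \(j\) and all nonzero \(f\in\fa^j\widehat O\). Then \(\len(O/\fa)\ge(c\rho)^c/c!\). The hypothesis holds if \(\fa^j\subseteq\fp^{[q]}\) whenever \(j\rho>q\).
\end{lemma}
\begin{proof}
The convex hull of \(\nu(\fa\widehat O)\) misses \((-\infty,\rho)^c\). It therefore lies in a half-space \(\gamma\cdot\bj\ge\rho\) with \(\gamma_i\ge0\) and \(\sum\gamma_i=1\). The monomials with \(\gamma\cdot\bj<\rho\) are independent modulo \(\fa\), and their number is at least the volume \(\rho^c/(c!\prod\gamma_i)\ge(c\rho)^c/c!\).

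If \(f\in\fa^j\widehat O\) has \(\lvert\nu(f)\rvert<j\rho\), choose \(i\) and \(q\) with \(i\lvert\nu(f)\rvert<q<ij\rho\). Then \(f^i\) shows that \(\fa^{ij}\not\subseteq\fp^{[q]}\).
\end{proof}

\subsection{Degree filtrations}
Let \(A\) be a finitely generated \(k\)-domain of dimension \(n\). Here and in \S\ref{sec:cartier}, any \(n\ge0\) is allowed.

\begin{definition}\label{def:filtration}
A \textsl{degree filtration} on \(A\) is an increasing exhaustive family of subspaces \((A_t)_{t\in\RR}\), possibly of infinite dimension, with \(A_t=0\) for \(t<0\), with \(1\in A_0\), and with \(A_tA_u\subseteq A_{t+u}\). For a \(d\)-dimensional subvariety \(W\subseteq\Spec A\), let \(h_W(t)\) be the dimension of the image of \(A_t\) in \(k[W]\), and set
\[
\deg W\coloneqq\liminf_{t\to\infty}d!\,h_W(t)/t^d\in[0,\infty].
\]
Let \(\fm\) be the ideal of \(r\) smooth closed points. For \(\theta>0\), set
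\[
G_\theta^\lambda\coloneqq\sum_{s-\theta t\ge\lambda}\fm^s\cap A_t,
\]
and let \(B_\theta\) be the common zero locus of \(G_\theta^{>0}=\bigcup_{\lambda>0}G_\theta^\lambda\).
\end{definition}

The filtration \(G_\theta\) is decreasing, exhaustive, and multiplicative, and \(B_\theta\) increases with \(\theta\).

\begin{proposition}\label{prop:count}
Let \(W\subseteq\Spec A\) be a subvariety of dimension \(d\) and codimension \(c\) whose local ring \((O,\fp)\) is regular. Let \(\beta,\theta>0\), and let \(\theta_{d+1},\dots,\theta_n>\theta\). Assume:
\begin{enumerate}
\item[\((a)\)] For \(i>d\), no \(i\)-dimensional subvariety containing \(W\) lies in \(B_{\theta_i}\).
\item[\((b)\)] \(G_\theta^\lambda\subseteq\fp^{[q]}\) whenever \(\lambda>\beta q\).
\end{enumerate}
Then, reading the right-hand side as \(r\) if \(c=0\), we have
\[
\frac{\deg W}{\theta^d}\prod_{i>d}\Bigl(1-\frac{\theta}{\theta_i}\Bigr)\le r\Bigl(\frac{\beta}{c}\Bigr)^c.
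\]
\end{proposition}
\begin{proof}
Write \(G=G_\theta\) and \(h(t,\lambda)=\dim A_t/(A_t\cap G^\lambda)\). For \(u>0\), we estimate
\[
I(u)\coloneqq\int_0^\infty\!\!\int_0^\infty h(\lfloor t\rfloor,\lambda)\,u^2\theta e^{-u(\theta t+\lambda)}\,dt\,d\lambda
\]
from both sides.

\step{1}{We have \(I(u)\le r(1-e^{-u})^{-n}\).}
Choose \(g_j\in\fm^{s_j}\cap A_{t_j}\) such that, for all integers \(s\) and \(t\), those with \(s_j=s\) and \(t_j\le t\) form a basis of the image of \(\fm^s\cap A_t\) in \(\fm^s/\fm^{s+1}\). Since \(A_t\cap\fm^s\subseteq G^\lambda\) for large \(s\), we have
\[
h(\lfloor t\rfloor,\lambda)\le\#\{j : t_j\le t,\ s_j-\theta t_j<\lambda\}.
\]
Integrating gives \(I(u)\le\sum_je^{-us_j}=r(1-e^{-u})^{-n}\).

\step{2}{A filtration of \(O\).}
Applying \((b)\) to powers shows that \(G^{>0}\subseteq\fp\). Using \((a)\), we choose successively a system of parameters \(f_n,\dots,f_{d+1}\) of \(O\) with \(f_i\in\fm^s\cap A_{s/\theta_i}\) for a common \(s>0\). Indeed, each of the finitely many components to be avoided is avoided by one such element, and we can take a general linear combination of suitable powers. Then \(f_i\in G^{w_i}\) for \(w_i=s(1-\theta/\theta_i)>0\). In particular, \(\len(O/G^\lambda O)\) is finite and grows at most polynomially.

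For a subquotient \(N\) of \(O\), let \(N^\lambda\) be the filtration induced by \(G^\lambda O\), and put
\[
\cH(N)\coloneqq\int_0^\infty\len(N/N^\lambda)\,ue^{-u\lambda}\,d\lambda.
\]
Lemma \ref{lem:colength} and \((b)\) give \(\cH(O)\ge(c/\beta u)^c\), which is read as \(1\) if \(c=0\). Set \(y_i=e^{-u\theta s/\theta_i}\) and \(z_i=e^{-uw_i}\). Since \(f_i^j(N/N^\lambda)\) is a quotient of \(N/N^{\lambda-jw_i}\), we have \(\cH(f_i^jN)\le z_i^j\cH(N)\). Therefore
\[
\sum_{j\ge0}y_i^j\,\cH\bigl(f_i^jN/f_i^{j+1}N\bigr)
=\cH(N)-(1-y_i)\sum_{j\ge1}y_i^{j-1}\cH(f_i^jN)
\ge\frac{1-z_i}{1-y_iz_i}\,\cH(N).
\]
Apply this to \(O\) and \(f_n\), then to each resulting subquotient and \(f_{n-1}\), and so on. We obtain cyclic \(O/(f)\)-modules \(N_\bj\), generated by the monomials \(f^\bj\), such that the \(N_\bj/N_\bj^\lambda\) are the successive quotients of a filtration of \(O/G^\lambda O\), and
\begin{equation}\label{eq:series}
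\sum_\bj y^\bj\,\cH(N_\bj)\ge\Bigl(\frac{c}{\beta u}\Bigr)^c\prod_{i>d}\frac{1-e^{-uw_i}}{1-e^{-us}}.
\end{equation}

\step{3}{The lower bound for \(I(u)\).}
Fix a composition series of \(O/(f)\), and choose \(t_0\) so that each factor is generated by an element of \(A_{t_0}\). Every factor is isomorphic to \(k(W)\). Hence the image of \(A_{t+t_0}\) in any quotient of \(O/(f)\) has dimension at least \(h_W(t)\) times the length of that quotient. It follows that
\[
h(t,\lambda)\ge\sum_\bj\len\bigl(N_\bj/N_\bj^\lambda\bigr)\,h_W\Bigl(t-t_0-\sum_ij_is/\theta_i\Bigr).
\]
For any finite \(v\le\deg W\), integration gives
\[
I(u)\ge\bigl(v-o(1)\bigr)(u\theta)^{-d}\sum_\bj y^\bj\,\cH(N_\bj)\qquad(u\to0).
\]
Combine this with \eqref{eq:series} and Step 1, multiply by \(u^n\), and let \(u\to0\).
\end{proof}

\section{Cartier operators on filtered algebras}\label{sec:cartier}
In this section, we find values of \(\beta\) for which hypothesis \((b)\) of Proposition \ref{prop:count} holds.

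\subsection{Adjunction}
A \textsl{Cartier operator} of level \(q>1\) on \(A\) is an additive map \(\phi\colon A\to A\) with \(\phi(f^qg)=f\phi(g)\). It \textsl{generates} at a smooth point if it agrees there with \(\Tr_q\) up to premultiplication by a unit, after trivializing \(\omega\). A nonzero operator generates on a dense open set, and its iterates generate wherever it does. Given a degree filtration, we say that \(\phi\) has \textsl{shift} \(\kappa\) if
\[
\phi(A_{t+\kappa})\subseteq A_{t/q+\kappa}\quad\text{for all }t.
\]
In that case \eqref{eq:pigeon} shows that \(G=G_\theta\) satisfies
\begin{equation}\label{eq:compatible}
\phi(G^{\lambda-\alpha})\subseteq G^{\lambda/q-\alpha}\quad\text{for all }\lambda,
\end{equation}
with \(\alpha=n+\theta\kappa\). Both conditions pass to iterates of \(\phi\).

\begin{lemma}\label{lem:adjunction}
Let \(G\) be a decreasing, exhaustive, multiplicative filtration of \(A\) by subspaces, with \(1\in G^0\), and let \(\phi\) satisfy \eqref{eq:compatible}. Let \(W\) be a component of the zero locus of \(G^{>0}\), with local ring \((O,\fp)\), and assume that \(\phi\) generates at \(\fp\). For \(\theta>0\), give \(\bar A=k[W]\) the degree filtration in which \(\bar A_t\) is the image of \(G^{-\theta t}\).

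Suppose that no nonzero Cartier operator on \(\bar A\) has shift less than \(-\Lambda\). Then \(G^\lambda\subseteq\fp^{[q]}\) whenever \(\lambda>(\alpha+\theta\Lambda)q\). In particular, \(\alpha+\theta\Lambda\ge0\).
\end{lemma}
\begin{proof}
Suppose that \(\sigma\in G^{\beta q}\setminus\fp^{[q]}\) with \(\beta>\alpha+\theta\Lambda\). Frobenius is flat on \(O\). After replacing \(\sigma\) by a power, we may thus assume that \(q\) is the level of an arbitrarily high iterate \(\phi^i\). By Lemma \ref{lem:socle} with \(S=G^{>0}\), there is a socle element \(\sigma'\in G^{\beta q-O(1)}\). By \eqref{eq:fedder}, the operator \(\phi^i(\sigma'\,\cdot\,)\) induces a nonzero Cartier operator on \(\bar A\). It sends \(\bar A_t\) into \(\bar A_{t/q-(\beta-\alpha)/\theta+O(1/q)}\), where the error is independent of \(t\). For large \(q\), it has a shift less than \(-\Lambda\), a contradiction.
\end{proof}

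\subsection{The index bound}
The next theorem plays the role of the bound on the index of a Fano variety. It allows arbitrary singularities and filtrations that are not finitely generated.

\begin{theorem}\label{thm:index}
Let \(A\) have a degree filtration, let \(\tau>0\), and let \(h_1,h_2,\dots\) be nonzero elements of \(A\). Assume that \(\deg V\ge\tau^{\dim V}\) for every subvariety \(V\) on which no \(h_j\) vanishes identically. If a nonzero Cartier operator on \(A\) has shift \(\kappa\), then \(\kappa\ge-2en/\tau\).
\end{theorem}
\begin{proof}
Rescale so that \(\tau=1\), and induct on \(n\). If \(n=0\), then \(\phi(A_0)\ne0\) forces \(\kappa\ge0\). Let \(n\ge1\), and suppose that \(\kappa<-2en\). Since \(k\) is uncountable, there is a closed point \(x\) at which \(\phi\) generates and no \(h_j\) vanishes. Take \(\fm=\fm_x\), and set
\[
\rho_i\coloneqq2+2e\,\frac{n-i}{n},\qquad\theta_i\coloneqq\frac1{\rho_i}\qquad(0\le i\le n).
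\]
Since \(x\in B_{\theta_0}\), there is a largest \(d\) with \(\dim_xB_{\theta_d}\ge d\). By maximality, \(B_{\theta_d}\) has a component \(W\ni x\) of dimension exactly \(d\), and hypothesis \((a)\) of Proposition \ref{prop:count} holds for \(\theta=\theta_d\). If \(d=n\), then \(G_\theta^{>0}=0\), and the proposition gives the false inequality \(2^n\le1\).

Let \(c=n-d\ge1\). The space \(\bar A_t\) of Lemma \ref{lem:adjunction} contains the image of \(A_t\), so the inductive hypothesis applies to \(\bar A\) and allows \(\Lambda=2ed\). Since \(0\le n+\theta(\kappa+2ed)<n-2e\theta c\), hypothesis \((b)\) holds for some positive \(\beta<n-2e\theta c\). Multiplying the conclusion of Proposition \ref{prop:count} by \(\rho_d^c\), we get
\[
\rho_d^d\Bigl(\frac{2e}{n}\Bigr)^cc!<\Bigl(\frac{n\rho_d}{c}-2e\Bigr)^c=\Bigl(\frac{2n}{c}\Bigr)^c.
\]
As \(c!\ge(c/e)^c\), this gives \(\rho_d^d<(n/c)^{2c}\). Put \(w=\sqrt{c/n}\in(0,1]\). Then
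\[
e^{2w}\le1+2w+(e^2-3)w^2\le2+(e^2-2)w^2\le2+2ew^2=\rho_d.
\]
Since \(d/c=w^{-2}-1\), taking logarithms yields \(w^{-1}-w<2\log(1/w)\). This contradicts \(\sinh y\ge y\) for \(y=\log(1/w)\ge0\).
\end{proof}

\section{Lower bounds for successive minima and Seshadri constants}\label{sec:minima}
We return to \(X\). Let \(M\) be ample and let \(\fa\) be a proper ideal sheaf of finite colength. Write \(B_\theta(\fa)\) for the common zero locus of the spaces \(H^0(X,\fa^s\otimes\cO_X(tM))\) with \(s>\theta t\). For \(\fa=\fm_x\), these are the loci that define the successive minima in \cite{AI20}. Multiplying sections shows that
\begin{equation}\label{eq:product}
B_{\theta/\sum\ell_i}\Bigl(\prod\nolimits_i\fm_{x_i}^{\ell_i}\Bigr)\subseteq\bigcup\nolimits_iB_\theta(\fm_{x_i}).
\end{equation}

Let \(\fm\) be the ideal of a finite set, and let \(W\subseteq X\) be a \(d\)-dimensional subvariety. To apply Proposition \ref{prop:count}, choose \(h\in H^0(t_0M)\) that is nonzero at these points and on \(W\). Let \(A\) be the coordinate ring of \(X_h=\{h\ne0\}\), and let \(A_t\) consist of the fractions \(g/h^j\) with \(g\in H^0(jt_0M)\) and \(jt_0\le t\). Then \(\deg W=M^d\cdot W\) and \(B_\theta=B_\theta(\fm)\cap X_h\). Hypothesis \((b)\) follows from the condition
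\begin{equation}\label{eq:b}
H^0\bigl(X,\fm^s\otimes\cO_X(tM)\bigr)\subseteq\fp^{[q]}\quad\text{whenever }s-\theta t>\beta q.
\end{equation}

\subsection{Successive minima}
\begin{theorem}\label{thm:minima}
Let \(\tau\ge1\) be an integer, let \(M=K+(n+1+\tau)L\), and let \(\fm\) be the ideal of \(r\) closed points. Set
\[
Q\coloneqq\Bigl(1+\frac{\tau}{8nr}\Bigr)^{1/n},\qquad\theta_d\coloneqq n(Q^d-1).
\]
Then \(\dim B_{\theta_d}(\fm)<d\) for \(1\le d\le n\).
\end{theorem}
\begin{proof}
Since \(M-\tau L\) is nef, \(M^i\cdot V\ge\tau^i\) for every \(i\)-dimensional subvariety \(V\). Suppose that \(d\) is the largest index for which the assertion fails, and let \(W\) be a \(d\)-dimensional component of \(B_{\theta_d}(\fm)\). If \(d=n\), Proposition \ref{prop:count} gives \((8r)^n\le r\), which is false. Thus \(c=n-d\ge1\).

Let \(\theta\) be the supremum of \(s/t\) over all sections of \(\fm^s\otimes\cO_X(tM)\), \(t\ge1\), that do not vanish on \(W\). Then \(0<\theta\le\theta_d\), and \(W\) is a component of \(B_\theta(\fm)\).

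\step{1}{Condition \eqref{eq:b} holds with \(\beta=n+\theta_d\bigl(1+2e(d+1)/\tau\bigr)\).}
We apply Lemma \ref{lem:adjunction} to the cone over \(W\), with
\[
R=\bigoplus_{t\ge0}H^0(tM),\qquad G^\lambda=\bigoplus_{t\ge0}H^0\bigl(\fm^{\lceil\theta t+\lambda\rceil}\otimes\cO_X(tM)\bigr).
\]
For large \(q\), choose \(g\in H^0((q-1)(M-K))\) that does not vanish on \(W\). Define \(\phi(f)=\Tr_q(gf)\in H^0((t+1)M)\) for \(f\in H^0((qt+1)M)\), and let \(\phi\) be zero in the other degrees. This Cartier operator generates over the locus \(g\ne0\), where the punctured cone is locally a product with \(\mathbf G_m\). It satisfies \eqref{eq:compatible} with \(\alpha=n+\theta\). It remains to verify the hypothesis of Theorem \ref{thm:index} for the \((d+1)\)-dimensional quotient \(\bar A\) of \(R\).

The space \(\bar A_t\) contains the image of \(H^0(t'M)\) for \(t'\le t\). By the choice of \(\theta\), for each \(j\ge1\) there is a nonzero homogeneous \(h_j\in\bar A\), of some degree \(t_j\ge1\), that lies in \(\bar A_{t_j/j}\). Let \(V\subseteq\Spec\bar A\) be a subvariety on which no \(h_j\) vanishes identically, and let \(i\) be the dimension of its image in \(W\). The image of \(H^0(tM)\) in \(k[V]\) has dimension at least \((\tau^i-o(1))t^i/i!\). This suffices if \(\dim V=i\).

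Otherwise, \(V\) is a cone of dimension \(i+1\). The space \(\bar A_{2t+t_j}\) contains \(h_j^lH^0(t'M)\) for \(t\le t'<t+t_j\) and \(0\le l\le jt/t_j\). These are at least \(jt\) subspaces in distinct degrees, so \(\deg V\ge j/2^{i+1}\). As \(j\) is arbitrary, \(\deg V=\infty\).

\step{2}{The numerical contradiction.}
Proposition \ref{prop:count} and \(\theta\le\theta_d\) give
\[
\Bigl(\frac{\tau}{\theta_d}\Bigr)^d\prod_{i>d}\Bigl(1-\frac{\theta_d}{\theta_i}\Bigr)\le r\Bigl(\frac{\beta}{c}\Bigr)^c,
\qquad\text{where}\quad
\prod_{i>d}\Bigl(1-\frac{\theta_d}{\theta_i}\Bigr)=Q^{dc}\prod_{j=1}^d\frac{Q^j-1}{Q^{c+j}-1}.
\]
Since \(1-Q^{-d}\le d\log Q\le d\tau/(8n^2)\), we have \(\beta\le nQ^d(1+\eta)\) for \(\eta=ed(d+1)/(4n^2)\). For \(j\le d\), we also have
\[
\frac{(Q^d-1)(Q^{c+j}-1)}{Q^j-1}=Q^n(1-Q^{-c-j})\frac{1-Q^{-d}}{1-Q^{-j}}\le(Q^n-1)\frac dj=\frac{\tau}{8nr}\cdot\frac dj.
\]
Substituting, we find
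\[
8^d\le\frac{d^d}{d!}\Bigl(\frac nc\Bigr)^c(1+\eta)^c.
\]
Put \(y=d/n\). Then \(\log(d^d/d!)\le d-1\), \(c\log(n/c)\le d(1-y/2)\), and \(c\eta\le0.7\,dy(1-y)+1\). Hence \(\log8\le2-y/2+0.7\,y(1-y)<2.02\), which is false.
\end{proof}

\subsection{Seshadri constants}
On curves, a degree computation replaces the index bound and gives the sharp constant. Let \(C\subseteq X\) be a curve with local ring \((O,\fp)\), normalization \(\tilde C\), and conductor \(\fc\). For an ideal \(\fa\) of finite colength, let \(\deg_C\fa\) be the colength of \(\fa\cO_{\tilde C}\). Thus \(\deg_C\fm_x=\mult_xC\).

\begin{lemma}\label{lem:curve}
If \(\sigma\in H^0(X,\fa^{[q]}\otimes\cO_X(D))\) is a socle element of \(O\), then
\[
q\deg_C\fa\le D\cdot C+(q-1)(K\cdot C+2)+\len(\cO_{\tilde C}/\fc).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:fedder}, \(\Tr_q(\sigma\,\cdot\,)\) induces a nonzero \(q^{-1}\)-linear map \(\cO_C((1-q)K-D)\to\fa\cO_C\). It restricts to a nonzero map from \(\mathcal A=\fc\,\cO_{\tilde C}((1-q)K-D)\) to \(\mathcal B=\fa\cO_{\tilde C}\). The latter is \(q^{-1}\)-linear over \(\cO_{\tilde C}\), because it is so generically. By duality for Frobenius, \(\mathcal A^{-1}\otimes\mathcal B^q\otimes\omega_{\tilde C}^{1-q}\) has a nonzero section, so its degree is nonnegative.
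\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}\((i)\)]
Let \(M=K+mL\), and use Theorem \ref{thm:minima} with \(r=1\). Since \(B_{\theta_1}(\fm_x)\) contains no curve, \(\varepsilon(M;x)\ge\theta_1\). For \(m=15n\), we have \(Q^n=11/4-1/(8n)>(1+1/n)^n\), so \(\theta_1>1\).

For the second bound, we may take \(m\) large. Let \(C\) be a curve of multiplicity \(\mu\ge1\) at \(x\), and assume that \(\theta\coloneqq M\cdot C/\mu\le nm^{1/n}\). Then \(\theta/\theta_2=O_n(m^{-1/n})\). Since \(C\subseteq B_\theta(\fm_x)\subseteq B_{\theta_2}(\fm_x)\), the curve \(C\) is a component of \(B_\theta(\fm_x)\).

We claim that \eqref{eq:b} holds with \(\beta=n+(K\cdot C+2)/\mu\). Consider a section of \(\fm_x^s\otimes\cO_X(tM)\) outside \(\fp^{[q]}\), and write \(s-\theta t=\beta'q\). Take \(p\)-th powers and apply Lemma \ref{lem:socle} to the sections defining \(B_\theta(\fm_x)\). This gives socle elements with \(s-\theta t\ge\beta'q-O(1)\) for all large \(q\). By \eqref{eq:pigeon} and Lemma \ref{lem:curve},
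\[
(s-nq)\mu\le t\theta\mu+q(K\cdot C+2)+O(1).
\]
Thus \(\beta'\le\beta\), as claimed. The section \(1\) shows that \(\beta\ge0\).

Put \(c=n-1\). Proposition \ref{prop:count}, applied to all numbers greater than \(\beta\), gives \(\beta\ge c\mu^{1/c}(1-\theta/\theta_2)\). By the inequality of arithmetic and geometric means,
\[
\theta+n\ge\beta+\frac{m-2}{\mu}\ge n(m-2)^{1/n}\Bigl(1-\frac{\theta}{\theta_2}\Bigr)^{c/n}=nm^{1/n}-O_n(1).\qedhere
\]
\end{proof}

\section{Effective jet ampleness}\label{sec:jets}
\subsection{Generating jets using successive minima}
We first record what a failure of jet generation means for Frobenius powers.

\begin{lemma}\label{lem:dual}
Let \(\fa\) have finite colength, and suppose that \(S^0(K+P)\) does not surject onto \(\cO_X(K+P)\otimes\cO_X/\fa\). Then there is a proper ideal \(J\supseteq\fa\) with the following property for \(q\gg0\). For every divisor \(D\) and every \(\sigma\in H^0(D)\) outside \(J^{[q]}\), the restriction of \(H^0(K+qP-D)\) to the subscheme defined by \((J^{[q]}:\sigma)\) is not surjective.
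\end{lemma}
\begin{proof}
Choose a nonzero functional \(\xi\) on the target that kills \(S^0(K+P)\). Let \(J\) be the largest ideal such that \(\xi\) kills \(J\cO_X(K+P)\). By \eqref{eq:fedder}, the map \(\xi(\Tr_q(\sigma\,\cdot\,))\) is nonzero and factors through the stated subscheme. For \(q\gg0\), it kills all global sections.
\end{proof}

The following criterion uses all the successive minima, where \cite{MS14,Mur24} use the smallest one.

\begin{proposition}\label{prop:jets}
Let \(M\) be ample, let \(0<\theta_1\le\dots\le\theta_n\), and suppose that \(\dim B_{\theta_d}(\fa)<d\) for all \(d\). Put \(\gamma=\ell/\theta_1+\sum_d1/\theta_d\). If \(P-\gamma M\) is ample, then \(S^0(K+P)\) surjects onto \(\cO_X(K+P)\otimes\cO_X/\fa^{\ell+1}\).
\end{proposition}
\begin{proof}
Suppose not, and take \(J\supseteq\fa^{\ell+1}\) as in Lemma \ref{lem:dual}. Choose \(f_d\in H^0(\fa^{s_d}\otimes\cO_X(t_dM))\), for \(d=n,\dots,1\), with \(s_d>\theta_dt_d\) and \(\dim V(f_d,\dots,f_n)<d\). Among the monomials \(\sigma=\prod f_d^{j_d}\) outside \(J^{[q]}\), take the one for which \((j_n,\dots,j_1)\) is lexicographically largest.

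By maximality, \(\prod_{i>d}f_i^{j_i}\) multiplies \((f_{d+1},\dots,f_n)\) into \(J^{[q]}\). Hence
\[
\prod_{i\le d}f_i^{j_i}\notin J^{[q]}+(f_{d+1},\dots,f_n).
\]
Modulo \((f_{d+1},\dots,f_n)\), the ideal \(\fa\) locally has a reduction with \(d\) generators. In this quotient, the pigeonhole principle gives \(\fa^{(d+\ell)q+O(1)}\subseteq(\fa^{\ell+1})^{[q]}\), as in \cite[\S4.3]{Mur24}. Thus \(\sum_{i\le d}j_is_i\le(d+\ell)q+O(1)\) for every \(d\). Summation by parts gives
\[
t\coloneqq\sum j_it_i\le\sum j_is_i/\theta_i\le q\gamma+O(1).
\]
By Fujita's vanishing theorem \cite{Fuj83}, \(H^0(K+qP-tM)\) restricts surjectively to the fixed finite scheme \(V(f_1,\dots,f_n)\) for \(q\gg0\). Since \((J^{[q]}:\sigma)\supseteq(f_1,\dots,f_n)\), this contradicts Lemma \ref{lem:dual}.
\end{proof}

\begin{corollary}\label{cor:jets}
Suppose that \(\dim B_{\theta_d}(\fm_x)<d\) for all \(d\) and all closed points \(x\). If \(P-(\ell+1)(\sum_d1/\theta_d)M\) is ample, then \(S^0(K+P)\) is \(\ell\)-jet ample.
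\end{corollary}
\begin{proof}
Apply the case \(\ell=0\) of Proposition \ref{prop:jets} to \(\fa=\prod\fm_{x_i}^{\ell_i}\), using \eqref{eq:product}.
\end{proof}

\subsection{Polynomial bounds and the case \texorpdfstring{\(a=0\)}{a=0}}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Put \(P=aK+bL\). For the first bound, it suffices to prove surjectivity modulo \(\fm^{\ell+1}\), where \(\fm\) is the ideal of \(r\le\ell+1\) points. Let \(Y=(1+(\ell+1+\log n)/(an))^n\), and apply Theorem \ref{thm:minima} with
\[
\tau=\lfloor b/a\rfloor-n-1\ge8nr(Y-1).
\]
Then \(\theta_1\ge(\ell+1+\log n)/a\) and \(\theta_d\ge d\theta_1\). Since \(\sum_{d\le n}1/d<1+\log n\), we get \(\gamma<a\). As \(P-aM\) is nef, Proposition \ref{prop:jets} applies. For \(a=1\), we have \(Y\le en(1+\ell/n)^n\) and \(8e<22\), which gives the statement on \(2K+bL\).

For the second bound, take \(M=K+15nL\) and \(r=1\). Then \(\theta_d\ge d\), and Corollary \ref{cor:jets} applies.
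\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}\((i)\)]
After enlarging \(C_n\), we may assume that \(\kappa\) is large. Let \(m=\lceil\alpha^n\rceil\) and \(M=K+mL\), so that \((n\alpha^n+1)L-M\) is nef. The locus \(B_\theta(\fm_x)\) is finite for \(\theta<\varepsilon(M;x)\). By Theorems \ref{thm:D}\((i)\) and \ref{thm:minima}, we can therefore use Corollary \ref{cor:jets} with \(\sum_d1/\theta_d=1/(n\alpha)+O_n(\alpha^{-2})\).
\end{proof}

\subsection{The sharp bound for jets of high order}
Corollary \ref{cor:jets} gives Theorem \ref{thm:B}\((i)\) with \(a\) in place of \(a+1\). To gain the last copy of \(K\), we use sections that vanish along the obstructing curve but stay outside a Frobenius power of its ideal.

\begin{proof}[Proof of Theorem \ref{thm:B}\((i)\)]
Put \(c=n-1\) and \(P=aK+bL\). As in the previous proof, Corollary \ref{cor:jets} with \(M=K+\lfloor b/a\rfloor L\) gives \(\ell\)-jet ampleness for \(\ell+1\le na^{c/n}b^{1/n}-O_n(a)\). This proves the assertion when \(a\) is large in terms of \(n\) and \(\delta\). We may therefore fix \(a\).

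Fix a small \(\epsilon>0\), and set
\[
l=\bigl\lfloor n(a+1)^{c/n}((1-2\epsilon)b)^{1/n}\bigr\rfloor,\qquad
b'=(1-\epsilon)b,\qquad
\varphi(t)=na^{c/n}(b'-t)^{1/n}\quad(t\le b').
\]
It suffices to prove that \(S^0(K+P)\) is \((l-1)\)-jet ample when \(b\) is large in terms of \(n\), \(a\), and \(\epsilon\). In this proof, \(O\) and \(o\) refer to \(b\to\infty\) and depend only on these three numbers. We write ``const'' for quantities that may depend on \(X\) and the other fixed data, but not on \(q\) or \(s\). As \(\epsilon\) is small, we have \(l-\varphi(t)\ge\epsilon l\) for \(0\le t\le b'\).

Suppose that surjectivity fails modulo \(\prod\fm_{x_i}^{\ell_i}\), where \(\ell_i\ge1\) and \(\sum\ell_i=l\). Take \(J\) as in Lemma \ref{lem:dual}. Set
\[
\Delta=\lceil n/\epsilon\rceil,\qquad w_i=\frac{\ell_i+\Delta}{l},\qquad\fb_s=\prod_i\fm_{x_i}^{\lceil w_is\rceil}.
\]
Then \(\sum w_i\le1+\Delta\), and Minkowski's inequality gives \(\sum w_i^n\le1+o(1)\). By \eqref{eq:pigeon}, we have \(\fb_{ql}\subseteq J^{[q]}\).

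Let \(m=\lceil b\log b\rceil\) and \(H=L+K/m\). A section of \textsl{degree} \(t\in m\NN\) means a section of \(tH\). Apply Theorem \ref{thm:minima} to \(mH\) with \(r=1\) and \(d=2\), and put \(\zeta=\theta_2/((1+\Delta)m)\). By \eqref{eq:product}, there are sections \(f_1,\dots,f_c\) of a common degree \(t_1\) that lie in \(\fb_{\zeta t_1}\) and cut out a one-dimensional scheme \(\Gamma\). We have
\[
T\coloneqq l/\zeta=O\bigl(b^{1/n}m^{1-2/n}\bigr)=o(b).
\]
For \(0\le t\le b'\), the divisor \(P_t\coloneqq P-(t+T)H=(a-o(1))K+(b-t-T)L\) is ample. Since \(b'-t\le(1-\epsilon)(b-t)\), Theorem \ref{thm:D}\((i)\) gives
\begin{equation}\label{eq:remaining}
\varepsilon(P_t;x)>\varphi(t)\quad\text{for all closed points }x.
\end{equation}

\step{1}{Fix \(t\in[0,b']\). If \(q\gg0\) and \(\sigma\notin J^{[q]}\) has degree at most \(qt\), then some component \(C\) of \(\Gamma\) satisfies \(\deg_C(J^{[q]}:\sigma)\ge qP_t\cdot C-\mathrm{const}\).}
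Multiply \(\sigma\) by the \(f_i\) for as long as the product can be kept outside \(J^{[q]}\). This adds at most \(qT\) to the degree, because \(\fb_{ql}\subseteq J^{[q]}\). The ideal \((f)\) contains a fixed product of ideals of components of \(\Gamma\). After multiplying by boundedly many fixed sections generating these ideals, we obtain \(\sigma'\notin J^{[q]}\) with \(\sigma'I_C\subseteq J^{[q]}\) for some component \(C\). Its degree is \(t'\le q(t+T)+\mathrm{const}\).

Put \(D=K+qP-t'H\) and \(J'=(J^{[q]}:\sigma)\). By Fujita vanishing, \(H^0(X,D)\to H^0(C,D)\) is surjective. Since \((J^{[q]}:\sigma')\supseteq I_C+J'\), Lemma \ref{lem:dual} gives \(H^1(C,J'\cO_C(D))\ne0\). The subsheaf \(\fc J'\cO_{\tilde C}(D)\) has finite colength, so it too has nonzero \(H^1\). Its degree is therefore at most \(2g(\tilde C)-2\), which proves the claim.

\step{2}{The obstructing curve.}
Taking \(t=0\) and \(\sigma=1\), we find a component \(C\) of \(\Gamma\) such that
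\begin{equation}\label{eq:obstruct}
P_0\cdot C\le\deg_CJ\le\sum\ell_i\mu_i,\qquad\mu_i\coloneqq\mult_{x_i}C.
\end{equation}
Fix this curve, with local ring \((O,\fp)\), and put \(\bar\mu=\sum w_i\mu_i\). By Theorem \ref{thm:D}\((i)\), there is an \(m'=O(b)\) with \((K+m'L)\cdot C\ge4l\max\mu_i\ge4P_0\cdot C\). This bounds \(K\cdot C\) from above. Together with \(K\cdot C\ge-(n+1)L\cdot C\) and \eqref{eq:obstruct}, it gives
\begin{equation}\label{eq:sizes}
K\cdot C=O(b)\,L\cdot C,\qquad H\cdot C=(1+o(1))\,L\cdot C,\qquad bL\cdot C=O(l\bar\mu).
\end{equation}

\step{3}{There is a \(t\in[0,b')\) such that, for all \(q\gg0\), some section \(\sigma_q\) of degree at most \(qt\) lies in \(\fb_{q(l-\varphi(t))}\) but not in \(\fp^{[q]}\).}
Let \(\fa(t,s)\) be the ideal sheaf generated by the sections of degree \(t\) in \(\fb_s\). Consider the triples \((t,s,\rho)\) for which \(\fa(t,s)\widehat O\) contains a nonzero \(g\) with \(\lvert\nu(g)\rvert<\rho\). They form a semigroup. Hence the set \(\Sigma\) of points \((t/\rho,s/\rho)\) has convex closure, and this closure contains \(\RR_{\ge0}\times\{0\}\). If \(\Sigma\) meets the open convex set
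\[
U=\{(t,s)\in\RR^2 : t<b',\ s>l-\varphi(t)\},
\]
then the powers \(g^{\lfloor q/\rho\rfloor}\notin\fp^{[q]}\) show that the sections \(\sigma_q\) exist.

Suppose that \(\Sigma\) misses \(U\). A separating line cannot be vertical, since the projections of the two sets to the \(t\)-axis overlap. So there are \(\beta\ge0\) and \(\theta\) such that \(s\le\beta+\theta t\) on \(\Sigma\), and \(\beta+\theta t\le l-\varphi(t)\) for all \(t\le b'\). Letting \(t\to-\infty\) shows that \(\theta>0\). Taking \(b'-t=a\theta^{-n/c}\) gives
\begin{equation}\label{eq:line}
l\ge\beta+ac\,\theta^{-1/c}+\theta b'.
\end{equation}
In particular, \(\theta/\zeta\le T/b'=o(1)\). For \(\beta'>\beta\) and \(s>\theta t\), Lemma \ref{lem:colength} gives
\begin{equation}\label{eq:local}
\len\bigl(O/\fa(t,s)O\bigr)\ge\frac1{c!}\Bigl(\frac{c(s-\theta t)}{\beta'}\Bigr)^c.
\end{equation}

Let \(\Psi(t)\) be the rank of the restriction of \(H^0(tH)\) to \(V(\fb_s)\). Choose a section \(h\) of some degree \(t_2>0\) that vanishes at no \(x_i\) and on no component of \(\Gamma\). Put \(j=\lceil s/(\zeta t_1)\rceil\). For \(t\ge s/\zeta+\mathrm{const}\), we have \((f)^j\subseteq\fa(t,s)\). In the same range, filtering by powers of \((f)\) shows that \(H^0(tH)\) restricts surjectively to \(V((f)^j,h)\). Therefore
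\begin{align*}
\Psi(t)-\Psi(t-t_2)&=\dim\frac{H^0(tH)}{H^0(\fb_s\otimes\cO_X(tH))+hH^0((t-t_2)H)}\\
&\ge\len\bigl(\cO_X/(\fa(t,s),h)\bigr)\ge t_2(H\cdot C)\len\bigl(O/\fa(t,s)O\bigr).
\end{align*}
Sum over the multiples \(t\) of \(t_2\) between \(s/\zeta+\mathrm{const}\) and \(s/\theta\). The total is at most \(\len(\cO_X/\fb_s)\sim s^n\sum w_i^n/n!\). Using \eqref{eq:local} and letting \(s\to\infty\), we find
\[
\frac{H\cdot C}{\theta}\Bigl(\frac{c}{\beta'}\Bigr)^c\Bigl(1-\frac{\theta}{\zeta}\Bigr)^n\le\sum w_i^n\le1+o(1).
\]
Thus \(\beta\ge(1-o(1))c\,\theta^{-1/c}\). Now \eqref{eq:line} and the inequality of arithmetic and geometric means give \(l\ge(1-o(1))\,n(a+1)^{c/n}b'^{1/n}\). This contradicts the definition of \(l\).

\step{4}{We have \(\sigma_q\in J^{[q]}\) for \(q\gg0\).}
Since \(w_i(l-\varphi(t))+\ell_i\varphi(t)/l\ge\ell_i+\Delta\epsilon\ge\ell_i+n\), we have
\[
(J^{[q]}:\sigma_q)\supseteq\prod_i\fm_{x_i}^{\lceil q\ell_i\varphi(t)/l\rceil}.
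\]
On any component \(C'\) of \(\Gamma\), this ideal has degree at most \(q\varphi(t)\max_i\mult_{x_i}C'+\mathrm{const}\). If \(\sigma_q\notin J^{[q]}\) for arbitrarily large \(q\), then Step 1 contradicts \eqref{eq:remaining} or the ampleness of \(P_t\).

\step{5}{Adjunction on \(C\).}
By Lemma \ref{lem:socle}, we can turn \(\sigma_q\) into a socle element of \(O\) by multiplying it by a monomial in the \(f_i\), say of degree \(qu\), and by a section of bounded degree. The product lies in both \(J^{[q]}\) and \(\fb_{q\zeta u}\). Since \(n\sum\mu_i\le l\bar\mu\), Lemma \ref{lem:curve} and \eqref{eq:pigeon} give, for \(q\gg0\),
\[
\max\bigl\{\deg_CJ,\ (\zeta u-l)\bar\mu\bigr\}\le\bigl(K+(b'+u)H\bigr)\cdot C+3.
\]
By \eqref{eq:sizes}, the right-hand side is \(O(l\bar\mu)(1+u/b)\). The second entry of the maximum thus gives \(u\le O(T)(1+u/b)\), so \(u=o(b)\). The first entry, \eqref{eq:obstruct}, and \eqref{eq:sizes} now give
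\[
3\ge\bigl(P-K-(b'+u+T)H\bigr)\cdot C=(a-1)K\cdot C+(\epsilon-o(1))\,bL\cdot C\ge(\epsilon-o(1))\,b.
\]
This is false for large \(b\).
\end{proof}

\section{Sharpness of the bounds}\label{sec:examples}
\subsection{A family of curves with a cuspidal fiber}
Our examples follow Miranda's idea of placing a very singular curve in a fibration with a section \cite[Example 5.2.1]{Laz04}. For \(n=2\), the cusps below are of the type occurring in the generalized Raynaud surfaces of \cite{GZZ22}.

\begin{proposition}\label{prop:example}
Let \(k\) be any algebraically closed field, and let \(\alpha\ge n\) be an integer. There are a pair \((X,L)\), a curve \(C\subseteq X\), and a point \(x\in C\) such that
\[
L\cdot C=1,\qquad\mult_xC=\alpha^{n-1},\qquad K\cdot C=(n-1)\alpha^n+O_n(\alpha^{n-1}),
\]
and such that \((K\cdot C+1)L-K\) is ample. If \(\alpha\) is a power of the characteristic, then \(x\) is a base point of \(S^0(K+bL)\) for \(1\le b\le\alpha^{n-1}\).
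\end{proposition}
\begin{proof}
Give \(z_0\) weight \(1\), and give \(z_i\) weight \(w_i=\alpha^{n-i}(\alpha+1)^{i-1}\) for \(1\le i\le n\). For \(1\le i<n\), the binomial \(F_i=z_{i+1}^\alpha-z_i^{\alpha+1}\) has weight \(d_i=\alpha w_{i+1}>w_n\). The maximal minors of the exponent matrix are the integers \(\pm w_i\), whose greatest common divisor is \(1\). Hence the \(F_i\) cut out the reduced monomial curve \(z_i=y^{w_i}\) in \(\mathbf A^n\). Its multiplicity at the origin is \(w_1=\alpha^{n-1}\).

\step{1}{The construction.}
Let \(S=\mathbf P^{n-1}\), with affine coordinates \(t_1,\dots,t_{n-1}\) centered at a point \(o\). Compactify the total space of \(\bigoplus_i\cO_S(3w_i)\) to a bundle with fiber \(\mathbf P(1,w_1,\dots,w_n)\). Define \(X\) in this bundle by
\[
F_i(z)+\sum_{w\cdot\bj<d_i}u_{i,\bj}\,z^\bj z_0^{d_i-w\cdot\bj}=0\qquad(1\le i<n).
\]
Here the \(u_{i,\bj}\in H^0(\cO_S(3(d_i-w\cdot\bj)))\) are general subject to \(u_{i,0}\equiv-t_i\), and \(u_{i,\bj}\equiv0\) for \(\bj\ne0\), modulo \(\fm_o^2\).

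Where \(z_0\ne0\) and away from the fiber over \(o\), the variable terms generate all \(1\)-jets. The usual dimension count shows that \(X\) is smooth of dimension \(n\) there. Where \(z_0\ne0\) on the fiber over \(o\), the Jacobian matrix with respect to \(t\) is invertible. So \(X\) is smooth there too, with \'etale coordinates \(z_1,\dots,z_n\). The locus \(z_0=0\) is a section \(E\) of \(X\to S\), cut out transversally in the smooth locus of the bundle, so \(X\to S\) is smooth along \(E\).

Every component of a fiber meets \(E\). Hence all fibers are irreducible curves, \(X\) is connected, and \(E\) is relatively ample of degree \(1\). Let \(C\) be the fiber over \(o\), and let \(x\) be its origin. Let \(L\) be the sum of \(E\) and the pullback of a sufficiently ample divisor on \(S\). Then both \(L\) and \((K\cdot C+1)L-K\) are ample.

\step{2}{The canonical degree.}
Along the affine part of \(C\), the sheaf \(\omega_X\) is generated by \(dz=dz_1\wedge\dots\wedge dz_n\). Under \(\omega_X|_C\cong\omega_C\), this generator corresponds to the residue \(dz/dF\). By homogeneity, the residue is a nonzero multiple of \(y^{\sum w_i-\sum d_i}\,dy/y\). Its order at infinity is
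\[
K\cdot C=\sum d_i-\sum w_i-1=(\alpha-1)\sum w_i-\alpha^n-1=(n-1)\alpha^n+O_n(\alpha^{n-1}).
\]

\step{3}{The base point.}
Let \(\alpha=q\) and \(1\le b\le q^{n-1}\). Trivialize \(L\) along the affine part of \(C\) using the canonical section of \(\cO_X(E)\). A section of \(K+qbL\) restricts on \(C\) to \(g\,dz\), where \(g\in k[y^{w_1},\dots,y^{w_n}]\) has degree at most
\[
K\cdot C+qb<(q-1)\sum w_i.
\]
Thus \(g\) is a combination of monomials in \(z\) other than \((z_1\cdots z_n)^{q-1}\). By Nakayama's lemma, the ideal of \(C\) at \(x\) is generated by the \(F_i\), and these lie in \(\fm_x^{[q]}\). The coefficient of \((z_1\cdots z_n)^{q-1}\) in the expansion of our section at \(x\) is therefore zero. This says that its image under \(\Tr_q\) vanishes at \(x\).
\end{proof}

\subsection{Proofs of the sharpness statements}
\begin{proof}[Proof of part \((ii)\) of Theorems \ref{thm:B}, \ref{thm:C}, and \ref{thm:D}]
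Suppose that a divisor \(D\) generates \(\ell\)-jets at \(x\). It then has a section of order \(\ell\) whose leading form does not vanish on the tangent cone of \(C\), so \(D\cdot C\ge\ell\mult_xC\). Apply this to \(D=K+aK+bL\) in Proposition \ref{prop:example}, with \(\alpha=\lfloor\ell/(n(a+1))\rfloor\). We obtain
\[
b\ge\ell\alpha^{n-1}-(a+1)K\cdot C\ge(a+1)\bigl(\alpha^n-O_n(\alpha^{n-1})\bigr)=\bigl(1-O_n(a/\ell)\bigr)b_*,
\]
which proves Theorem \ref{thm:B}\((ii)\).

For Theorem \ref{thm:C}\((ii)\), use the proposition with parameter \(q\gg0\), and put \(\kappa=K\cdot C+1\). Then \((\kappa/(n-1))^{1/n}=q+O_n(1)\), as required.

For Theorem \ref{thm:D}\((ii)\), use the proposition with \(\alpha=\max\{n,\lfloor m^{1/n}\rfloor\}\). Then
\[
\varepsilon(K+mL;x)\le\frac{K\cdot C+m}{\alpha^{n-1}}=nm^{1/n}+O_n(1).\qedhere
\]
\end{proof}

\end{document}
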